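\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Dist}{\mathsf{dist}}
\newcommand{\Rank}{\mathsf{rank}}
\newcommand{\Query}{\mathsf{query}}
\newcommand{\Back}{\mathsf{back}}
\newcommand{\Finish}{\mathsf{finish}}
\newcommand{\Vo}{V^{\circ}}

\title{Approximate Single-Source Distance Sensitivity Oracles\\ for Multiple Failures in Nearly Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{$f$-failure single-source distance sensitivity oracle} for a weighted graph $G$ and a source $s$ receives a destination $t$ and a set $F$ of at most $f$ failed vertices, and estimates the distance from $s$ to $t$ in $G-F$. For $f=1$, Harada, Kitamura, Izumi, and Masuzawa (ESA 2024) built a $(1+\eps)$-approximate oracle for directed graphs in nearly linear time, and asked whether two failures can be handled in $\Ot(n^2)$ time. We show that nearly linear time suffices for \emph{every constant} $f$. For a directed graph with $n$ vertices, $m$ edges, and weights in $[1,W]$, we deterministically construct a $(1+\eps)$-approximate $f$-failure oracle of size $\Ot(n)$ and query time $\Ot(1)$ in $\Ot(m+n)$ time.\footnote{Whenever $\Ot(\cdot)$ is used, $f$ is a constant, and factors polynomial in $\log(nW)$ and $1/\eps$ are hidden.} The smallest previous oracle for more than one failure with such a query time has size $\Ot(n^{3/2})$, and is limited to two edge failures in undirected graphs. To our knowledge, our bounds are new even for reachability when $f\ge3$. The construction also yields a subgraph with $\Ot(n)$ edges that preserves all distances from $s$ within a factor of $1+\eps$ under any $f$ failures.
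\end{abstract}

\section{Introduction}
\subsection{Background and Our Result}

When a few nodes of a network fail, one would like to learn the new distances from a source without running a shortest path algorithm again. A \emph{distance sensitivity oracle} is a data structure for this task. We consider a directed graph $G$ with edge weights in $[1,W]$ and a fixed source $s$. A query consists of a destination $t$ and a set $F$ of at most $f$ failed vertices. Exact answers can require $\Omega(m)$ space already for $f=1$~\cite{DTCR08}, so a compact oracle has to approximate. Extending the terminology of~\cite{HKIM24}, we call an oracle with approximation factor $\alpha$ an \emph{$f$-failure $\alpha$-VSDO}.

The case $f=1$ is well understood. Baswana, Choudhary, Hussain, and Roditty~\cite{BCHR20} gave a $(1+\eps)$-VSDO of size $\Ot(n)$ and query time $\Ot(1)$. The main theorem of Harada, Kitamura, Izumi, and Masuzawa~\cite{HKIM24} states that an oracle with such bounds can be constructed in
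$O(\eps^{-1}\log^4 n\log(nW)\,(m+n\eps^{-1}\log^3 n\log(nW)))$ time.

Much less is known for $f\ge 2$ (see Table~\ref{table:known}). Applying~\cite{HKIM24} to every choice of $f-1$ failed vertices costs $\Ot(n^f)$ space and $\Ot(mn^{f-1})$ time. For two failures and a \emph{single} destination, Chechik and Zhang~\cite{CZ24} achieved $\Ot(n^2)$ time, and it is asked in~\cite{HKIM24} whether the same is possible for all destinations. Subquadratic size was obtained only recently: Das and Gupta~\cite{DG26} handle two edge failures in undirected graphs with $\Ot(n^{3/2})$ space. They name subquadratic size for general $f$ as one of the main questions of the area. For directed graphs and $f\ge3$, we know of no oracle with subquadratic size and polylogarithmic query time even for deciding whether $t$ is reachable from $s$ in $G-F$.

We answer these questions by extending the theorem of~\cite{HKIM24} to any constant number of failures.

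\begin{theorem}\label{thm:main}
Let $G$ be a directed graph with edge weights in $[1,W]$, and let $s\in V(G)$, $\eps\in(0,1]$, and $f\ge1$. An $f$-failure $(1+\eps)$-VSDO for $G$ and $s$ can be constructed deterministically with
\begin{align*}
\text{size}\quad & \eps^{-f}\, n\log(nW)\cdot(\log n)^{O(f^2)},\\
\text{construction time}\quad & \eps^{-f}\,(m+n)\log(nW)\cdot(\log n)^{O(f^2)},\\
\text{query time}\quad & \eps^{-2f}\log\log(nW)\cdot(\log n)^{O(f^2)}.
\end{align*}
\end{theorem}

For constant $f$, polynomially bounded $W$, and $\eps\ge1/\mathrm{polylog}(n)$, each bound is within a polylogarithmic factor of the trivial lower bound. For $f=1$, the theorem removes the term of the construction time of~\cite{HKIM24} that is quadratic in $\eps^{-1}\log(nW)$. It does not improve the size, the query time, or the powers of $\log n$ in that case.

The edges used by the oracle form a sparse fault-tolerant subgraph. We are not aware of an earlier proof that such subgraphs exist for $f\ge2$.

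\begin{theorem}\label{thm:subgraph}
Within the construction time of Theorem~\ref{thm:main}, one can compute a spanning subgraph $G'$ of $G$ with maximum in-degree $\eps^{-f}\log(nW)\cdot(\log n)^{O(f^2)}$ such that
$\Dist_{G'-F}(s,t)\le(1+\eps)\cdot\Dist_{G-F}(s,t)$ for all $F\subseteq V(G)\setminus\{s\}$ with $|F|\le f$ and all $t\notin F$.
\end{theorem}

\begin{corollary}\label{cor:more}
For every constant $f$, there are deterministic oracles with query time $\Ot(1)$ for the following problems.
\begin{enumerate}
\item Single-source $(1+\eps)$-approximate distances, and in particular single-source reachability, under $f$ failures of vertices or edges in a directed or undirected graph. The size is $\Ot(n)$ and the construction time is $\Ot(m+n)$.
\item The all-pairs version of the first problem. The size is $\Ot(n^2)$ and the construction time is $\Ot(mn+n^2)$.
\item Deciding whether a directed graph is strongly connected after $f$ edge failures. The size is $\Ot(n)$ and the construction time is $\Ot(m+n)$.
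\end{enumerate}
\end{corollary}

Our proof is an induction on the number of failures, applied to a more general problem: the edges leaving $s$ are released over time, and a query also specifies a time. Without failures, this is essentially the problem solved by Bernstein's progressive Dijkstra algorithm~\cite{Ber10}, which is the main tool of~\cite{HKIM24}. The new point is that time and failures can be handled together. We show that one failure can always be replaced by a choice of time, at the price of polylogarithmically many copies of each vertex and polylogarithmically many subqueries.

\begin{table}[t]
\caption{Oracles for single-source queries with a constant number of failures. V/E stands for vertex/edge failures, D/U for directed/undirected graphs, and ``reach'' for reachability only. A dagger marks an all-pairs oracle, and $\delta>0$ is any constant. Construction times are listed only for \cite{HKIM24} and this paper.}
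\label{table:known}
\centering\small
\begin{tabular}{ccccccc}
\hline
ref & failures & input & apx. & size & query & construction\\
\hline
\cite{BCHR20} & 1, V/E & D & $1+\eps$ & $\Ot(n)$ & $\Ot(1)$ & \\
\cite{HKIM24} & 1, V & D & $1+\eps$ & $\Ot(n)$ & $\Ot(1)$ & $\Ot(m+n)$\\
\cite{DP09}$^\dagger$ & 2, V/E & D & 1 & $\Ot(n^2)$ & $\Ot(1)$ & \\
\cite{Cho16} & 2, V & D & reach & $O(n)$ & $O(1)$ & \\
\cite{DG26} & 2, E & U & $1+\eps$ & $\Ot(n^{3/2})$ & $\Ot(1)$ & \\
\cite{CCFK17}$^\dagger$ & $f$, E & U & $1+\eps$ & $\Ot(n^2)$ & $\Ot(1)$ & \\
\cite{DGR21}$^\dagger$ & $f$, V & U & $1+\eps$ & $\Ot(n^{2+\delta})$ & $\Ot(1)$ & \\
\cite{BCR18} & $f$, V/E & D & reach & $O(n)$ & $O(n)$ & \\
\cite{BS19}$^\dagger$ & $f$, V/E & D & reach & $\Ot(n^2)$ & $\Ot(1)$ & \\
\textbf{This paper} & $f$, V/E & D & $1+\eps$ & $\Ot(n)$ & $\Ot(1)$ & $\Ot(m+n)$\\
\hline
\end{tabular}
\end{table}

\subsection{Related Work}

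Harada and Terao~\cite{HT26} compute all exact single-source distances under $f\ge2$ edge failures in $O(n^{f+1}\log n)$ time, which nearly matches the size of the explicit output. Anand, Saranurak, and Wang~\cite{ASW26} solve the third problem of Corollary~\ref{cor:more} with $n^{1+o(1)}$ space and $n^{o(1)}$ query time, using a rooted form of flow augmentation. Our corollary makes both $n^{o(1)}$ factors polylogarithmic.

Sparse fault-tolerant subgraphs for a single source were known for factor $1+\eps$ and one failure~\cite{BCHR20}, for reachability and $f$ failures~\cite{BCR18}, and for factor $2f+1$ and $f$ edge failures in undirected graphs~\cite{BGLP22}.

Several of our tools come from earlier work. Reduced weights~\cite{Joh77} and heavy paths~\cite{ST83} are classical, and the latter were applied to single-source oracles in~\cite{BK13}. Keeping only the extreme usable vertex of a path for each length threshold is an idea found in~\cite{BCHR20,Tho04}. G\'orkiewicz and Karczmarz~\cite{GK25} study approximate distances under insertions of source edges and under offline insertions. The recursion on time intervals in Section~\ref{sec:timed} is a variant of their offline method, modified so that it also works in the presence of failures. Apart from Dijkstra's algorithm, no earlier result is used without proof.

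\section{Preliminary}

The input $G$ is a simple directed graph with $n\ge4$ vertices. Logarithms are binary, and $\lambda=\lceil\log n\rceil$. Size is counted in words. A word holds a vertex name, a pointer, or a length, and arithmetic on words takes constant time.

The graphs we construct may have parallel edges and edges of weight zero. We write $H-F$ for the graph $H$ with the vertices of $F$ deleted, $w(R)$ for the length of a walk $R$, and $R[u,v]$ for the subpath of a path $R$ from $u$ to $v$. The distance $\Dist_H(u,v)$ is $\infty$ if there is no $u$-$v$ path. Trees are directed away from their roots, and ancestors are said to be \emph{above} their descendants.

\begin{definition}[$f$-failure $(1+\eps)$-VSDO]
An \emph{$f$-failure $(1+\eps)$-VSDO} for $G$ and $s$ receives a set $F\subseteq V(G)\setminus\{s\}$ with $|F|\le f$ and a vertex $t\notin F$. It returns a value between $\Dist_{G-F}(s,t)$ and $(1+\eps)\cdot\Dist_{G-F}(s,t)$.
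\end{definition}

In a rooted forest with fewer than $n$ vertices, let every non-leaf vertex select the edge to one child with a largest subtree. The selected edges partition the vertices into \emph{heavy paths}. The \emph{level} of a vertex is the number of unselected edges between it and its root. All vertices of a heavy path have the same level. An unselected edge at least halves the subtree size, so levels lie in $\{0,\dots,\lambda-1\}$.

\section{Technical Outline}\label{sec:outline}

This section gives the two reductions of our induction. Their proofs are in Appendices~\ref{app:core} and~\ref{app:timed}. We fix a distance scale $\Delta>0$ and work with additive errors. The scales are combined in Section~\ref{sec:whole}.

\begin{definition}[Timed graph]
A \emph{timed graph} $H$ is a directed graph with nonnegative weights on a vertex set $\{s\}\cup\Vo(H)$, where $\Vo(H)\subseteq V(G)\setminus\{s\}$, that satisfies the following conditions.
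\begin{itemize}
\item No edge enters $s$. Each edge leaving $s$, called a \emph{source edge}, has a \emph{release time} in $\{0,\dots,2^\lambda-1\}$. A source edge with release time $0$ is \emph{initial}.
\item Every vertex of $\Vo(H)$ is the head of an initial edge of weight at most $\Delta$.
\end{itemize}
Let $H(j)$ be $H$ without the source edges released after time $j$. For $F\subseteq\Vo(H)$ and $t\in\Vo(H)\setminus F$, let $d_H(j,F,t)=\Dist_{H(j)-F}(s,t)$. This value is always at most $\Delta$.
\end{definition}

Let $T$ be a shortest path tree of $H$ rooted at $s$, computed with all source edges present. The \emph{core} of $(H,T)$ is the set of vertices in $\Vo(H)$ whose path in $T$ starts with an initial edge.

\begin{definition}[Timed oracle and core oracle]
An \emph{$(r,\eta)$-timed oracle} for $H$ receives $(j,F,t)$ with $|F|\le r$, and returns a value $H.\Query(j,F,t)$ between $d_H(j,F,t)$ and $d_H(j,F,t)+\eta$. An \emph{$(r,\eta)$-core oracle} for $(H,T)$ is required to do so only when $F$ contains a vertex of the core.
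\end{definition}

Section~\ref{sec:core} builds a core oracle for $r$ failures from timed oracles for $r-1$ failures. Section~\ref{sec:timed} builds a timed oracle for $r$ failures from core oracles for $r$ failures. A core oracle for $r=0$ has no queries to answer, which ends the recursion. In both sections, $\eta\in(0,\Delta]$ is a parameter, and ties among shortest path trees and heavy paths may be broken arbitrarily.

\subsection{Sub-oracle for Failures in the Core}\label{sec:core}

Let $r\ge1$, let $X$ be the core of $(H,T)$, and let $p(v)=\Dist_H(s,v)$. Let $\bar H$ be $H$ with the reduced weights $\bar w(u,v)=w(u,v)+p(u)-p(v)\ge0$. Then $\bar H$ is a timed graph in which all edges of $T$ have weight zero, and
\begin{equation}\label{eq:reduced}
d_H(j,F,t)=p(t)+d_{\bar H}(j,F,t).
\end{equation}

To see the idea, suppose that a path $P$ of $T$ leads from $s$ into the core and contains exactly one failed vertex $x$. The vertices of $P$ above $x$ are at reduced distance zero. Below $x$, reduced distances do not increase along $P$. Delete the vertices of $P$ other than $s$, and turn their outgoing edges into source edges. If these are released from top to bottom, a suitable time describes the paths leaving $P$ above $x$. If they are released from bottom to top, a suitable time describes the paths leaving $P$ at or below a given vertex under $x$. In both graphs, $x$ no longer counts as a failure.

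There are two obstacles. The path $P$ may contain several failures, and a shortest path may return to $P$ so often that we cannot afford one subquery per return. We overcome both by deleting only a part of $P$, selected by a few bits of the positions on $P$.

\paragraph{Auxiliary graphs.}
Decompose the forest $T[X]$ into heavy paths. For each level $i$, concatenate the heavy paths of level $i$, each written from top to bottom, into a list $L_i$. Let $\iota(v)\in\{0,\dots,n-2\}$ be the \emph{index} of $v$ in its list. We number the bits of an index by $1,\dots,\lambda$, where bit $q$ has value $2^{q-1}$. The next two notions refer to a fixed level $i$.
\begin{itemize}
\item For $0\le q\le\lambda$, a \emph{$q$-block} consists of the vertices of $L_i$ with a common value of $\lfloor\iota(v)/2^q\rfloor$. The total order $\preceq_q$ on $L_i$ lists the $q$-blocks by \emph{increasing} index, and the vertices within each block by \emph{decreasing} index. Let $\Rank_q(v)\in\{1,\dots,n-1\}$ be the position of $v$ in this order.
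\item A \emph{mask} is a set $C\subseteq\{1,\dots,\lambda\}$ with $|C|\le2r$. Let $Z_C$ be the set of vertices of $L_i$ whose index has a zero at every bit in $C$.
\end{itemize}
For every level $i$, mask $C$, and $0\le q\le\lambda$, we construct the following \emph{auxiliary graphs}.
\begin{enumerate}
\item The graph $A_{i,C}$ is $\bar H-Z_C$.
\item The graph $A_{i,C,q}$ is obtained from $A_{i,C}$ in two steps. First, remove all source edges that are not initial. Then, for each edge $(u,v)$ of $\bar H$ with $u\in L_i$ and $v\notin Z_C$, add a source edge $(s,v)$ with weight $\bar w(u,v)$ and release time $\Rank_q(u)$. We call it the \emph{copy} of $(u,v)$.
\end{enumerate}
These are timed graphs, and there are at most $\lambda(\lambda+2)(\lambda+1)^{2r}$ of them. In each one, the in-degree of a vertex is at most twice its in-degree in $H$. We equip each with an $(r-1,\eta)$-timed oracle.

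\paragraph{Structure of a query.}
Fix a query $(j,F,t)$ with $|F|\le r$ and $F\cap X\neq\emptyset$, and write $D(v)=d_{\bar H}(j,F,v)$. A vertex $v$ is \emph{intact} if $v\in X$ and the $s$-$v$ path in $T$, including $v$, avoids $F$. In that case $D(v)=0$.

Let $i$ be the smallest level of a vertex in $F\cap X$. Let $x$ be the vertex of $F\cap L_i$ with the smallest index, and put $F'=F\setminus\{x\}$. We partition $L_i\setminus\{x\}$ into \emph{zones}:
\begin{align*}
J_0&=\{v\in L_i:\iota(v)<\iota(x)\},\\
J_q&=\{v\in L_i:\iota(v)>\iota(x),\text{ and $q$ is the highest bit in which they differ}\}\qquad(1\le q\le\lambda).
\end{align*}
Each zone is an interval of $L_i$. If $q\ge1$ and $J_q\neq\emptyset$, then bit $q$ of $\iota(x)$ is zero, and $J_q$ consists of the vertices in the $q$-block of $x$ whose bit $q$ is one. In particular, $J_q\cap Z_C=\emptyset$ whenever $q\in C$.

A nonempty zone is \emph{dirty} if it meets $F$, and \emph{clean} otherwise. There are at most $r-1$ dirty zones, and $J_0$ is not one of them. A mask $C$ is \emph{admissible} if $x\in Z_C$ and $q\in C$ for every dirty zone $J_q$. Then $Z_C\cap F=\{x\}$, so $F'$ is a valid failure set for the oracles of $A_{i,C}$ and $A_{i,C,q}$.

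The first lemma explains the choice of the orders $\preceq_q$.

\begin{lemma}\label{lma:order}
Let $J_q$ be a clean zone, let $b\in J_q$, and let $u\in L_i$ satisfy $u\preceq_q b$. Then $u$ is intact, or $T$ contains a $b$-$u$ path lying within $J_q$. Consequently $u\notin F$ and $D(u)\le D(b)$, and if $b$ is intact then so is $u$.
\end{lemma}

The second lemma cuts a shortest path into few pieces, each of which survives in some auxiliary graph. The pieces are numbered backward from $t$.

\begin{lemma}\label{lma:pieces}
Suppose that $t$ is not intact. Then there are an integer $1\le g\le4\lambda$, distinct vertices $t=y_0,y_1,\dots,y_g$, and, for each $1\le h\le g$, an admissible mask $C_h$ and a $y_h$-$y_{h-1}$ path $R_h$ in $\bar H(j)-F$, with the following properties.
\begin{enumerate}
\item[(P1)] $\sum_{h=1}^g\bar w(R_h)\le D(t)$.
\item[(P2)] Each of $y_1,\dots,y_{g-1}$ lies in a clean zone. The vertex $y_g$ is either $s$ or an intact vertex in a clean zone.
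\item[(P3)] No vertex of $R_h$ other than $y_h$ lies in $Z_{C_h}$. If $h\ge2$, the zone containing $y_{h-1}$ is disjoint from $Z_{C_h}$.
\end{enumerate}
\end{lemma}

\paragraph{Query algorithm.}
The vertices $y_h$ are unknown, so we search backward from $t$. By Lemma~\ref{lma:order}, it is enough to remember one vertex for each clean zone and each rounded length. We use two subroutines for a vertex $v\in\Vo(H)\setminus F$.
\begin{itemize}
\item $\Finish(v)$ is zero if $v$ is intact. Otherwise, it is the minimum of $A_{i,C}.\Query(j,F',v)$ over all admissible $C$ with $v\notin Z_C$, and $\infty$ if there is no such $C$.
\item $\Back(v,C,q,\alpha)$ is defined for an admissible $C$ with $v\notin Z_C$, a clean zone $J_q$, and $\alpha\ge0$. Say that $b\in J_q$ \emph{passes} if $A_{i,C,q}.\Query(\Rank_q(b),F',v)\le\alpha$. Order $J_q$ by $\preceq_q$. If its last vertex does not pass, return nothing. Otherwise, use binary search to return a passing vertex that is either the first of $J_q$ or immediately preceded by a vertex that does not pass.
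\end{itemize}
The answers of an approximate oracle need not be monotone in time, but the binary search does not require this. It makes $O(\lambda)$ subqueries, and has the following property for every $y\in J_q$:
\begin{equation}\label{eq:search}
\text{if all $b\in J_q$ with $y\preceq_q b$ pass, then $\Back$ returns a vertex $b'\preceq_q y$.}
\end{equation}
Algorithm~\ref{alg:core} gives the whole search. A \emph{state} $(v,a)$ records the inequality $D(t)\le D(v)+a\eta$.

\begin{algorithm}[t]
\caption{Answering a query $(j,F,t)$ with $F\cap X\ne\emptyset$}\label{alg:core}
\begin{algorithmic}[1]
\State $K\gets\lceil\Delta/\eta\rceil+8\lambda$ and $S_0\gets\{(t,0)\}$
\For{$h=1,\dots,4\lambda$}
  \For{each $(v,a)\in S_{h-1}$ and each admissible mask $C$ with $v\notin Z_C$}
    \For{each clean zone $J_q$ and each $a'\in\{a,\dots,K\}$}
      \If{$\Back(v,C,q,(a'-a)\eta)$ returns a vertex $b$}
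        \State make $b$ a candidate for $(h,q,a')$
      \EndIf
    \EndFor
  \EndFor
  \State $S_h\gets\{(b,a'): b\text{ is the $\preceq_q$-first candidate for $(h,q,a')$, for some }q\}$
\EndFor
\State \Return $p(t)+\min\{a\eta+\Finish(v):(v,a)\in S_0\cup\dots\cup S_{4\lambda}\}$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lma:core}
Given $(r-1,\eta)$-timed oracles for the auxiliary graphs, Algorithm~\ref{alg:core} is an $(r,8\lambda\eta)$-core oracle for $(H,T)$. Both the number of its subqueries and its remaining running time are at most $(\Delta/\eta)^2\lambda^{O(r)}$.
\end{lemma}

\subsection{Construction of Timed Oracles}\label{sec:timed}

If $F$ avoids the core, the tree paths to all core vertices survive, and the core can be merged into the source. We combine this observation with a recursion on time. A small penalty on recently released edges ensures that a vertex stays outside the core only when its distance drops noticeably.

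We assign timed graphs $H_I$ to dyadic intervals $I=[j_1,j_2]$, starting with $H_{[0,2^\lambda-1]}=H$. An interval is processed as follows.
\begin{enumerate}
\item Obtain $H_I^+$ from $H_I$ by changing the source edges. Those released after $j_2$ are removed. Those released in $(j_1,j_2]$ become heavier by $\eta$. Those released at or before $j_1$ become initial.
\item Compute a shortest path tree $T_I$ of $H_I^+$. Let $p_I$ be its distance function, let $X_I$ be the core of $(H_I^+,T_I)$, and let $U_I=\Vo(H_I)\setminus X_I$.
\item If $U_I=\emptyset$, stop. Otherwise, obtain $H'_I$ from $H_I-X_I$ as follows. For each edge $(u,v)$ of $H_I$ with $u\in X_I$ and $v\in U_I$, add an initial edge $(s,v)$ of weight $p_I(u)+w(u,v)$, again called the \emph{copy} of $(u,v)$. Assign $H'_I$ to both halves of $I$, and process them recursively.
\end{enumerate}
Both $H_I^+$ and $H'_I$ are timed graphs, and no in-degree increases. Note that the penalty $\eta$ is not passed on to $H'_I$. If $j_1=j_2$, all source edges of $H_I^+$ are initial, so $U_I=\emptyset$.

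\begin{lemma}\label{lma:copies}
Every vertex of $\Vo(H)$ belongs to $H_I$ for at most $1+2\lambda\Delta/\eta$ processed intervals $I$.
\end{lemma}

A query $(j,F,t)$ starts at $I=[0,2^\lambda-1]$. If $F\cap X_I\ne\emptyset$, it is answered by a core oracle for $(H_I^+,T_I)$. Otherwise, if $t\in X_I$, the answer is $p_I(t)$. Otherwise $F\cup\{t\}\subseteq U_I$, and the query moves to the half of $I$ containing $j$.

\begin{lemma}\label{lma:timed}
Let $r\ge0$. Given $(r,8\lambda\eta)$-core oracles for all pairs $(H_I^+,T_I)$, this procedure is an $(r,10\lambda\eta)$-timed oracle for $H$. It takes $O((r+1)\lambda^2)$ time in addition to at most one core query.
\end{lemma}

\section{Whole Construction and Query Processing}\label{sec:whole}

Let $\kappa=\lceil\log(2nW)\rceil$. For each scale $\Delta=2^k$ with $0\le k\le\kappa$, we turn $G$ into a timed graph $G_\Delta$. We remove the edges entering $s$, add an edge $(s,v)$ of weight $\Delta$ for every $v\ne s$, and make all source edges initial. Then
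\begin{equation}\label{eq:cap}
d_{G_\Delta}(0,F,t)=\min\{\Dist_{G-F}(s,t),\Delta\}.
\end{equation}
Let $T_\Delta$ be a shortest path tree of $G_\Delta$. Its core is all of $V(G)\setminus\{s\}$. Put
\[
\eta_r=\frac{\eps\Delta}{4\,(10\lambda)^{f-r+1}}\qquad(0\le r\le f),
\]
so that $\eta_{r+1}=10\lambda\eta_r$. We define two mutually recursive procedures.
\begin{itemize}
\item $\textsf{Core}(H,T,r)$ does nothing if $r=0$. Otherwise, it applies Section~\ref{sec:core} with $\eta=\eta_r$, and calls $\textsf{Timed}(A,r-1)$ for each auxiliary graph $A$ with $\Vo(A)\ne\emptyset$.
\item $\textsf{Timed}(H,r)$ applies Section~\ref{sec:timed} with $\eta=\eta_r$, and calls $\textsf{Core}(H_I^+,T_I,r)$ for each processed interval $I$.
\end{itemize}
The oracle is built by calling $\textsf{Core}(G_\Delta,T_\Delta,f)$ for every scale.

A triple $(H,T,r)$ on which $\textsf{Core}$ is called is an \emph{instance}. For each instance we keep the sorted array of its vertices, their distances $p$, the core, the lists $L_i$ together with levels and indices, preorder intervals of $T$ for ancestor tests, and pointers to the substructures. The edges of $H$ are discarded.

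Consider a query $(F,t)$. If $t=s$, we return zero. Otherwise, let $\ell_k$ be the answer of the core oracle of scale $2^k$ to $(0,F,t)$. When $F=\emptyset$, we use the stored distance to $t$ instead. We say that $k$ \emph{succeeds} if $\ell_k<2^k$. The index $0$ never succeeds. If $\kappa$ does not succeed, we return $\infty$. Otherwise, we find by binary search an index $k$ that succeeds while $k-1$ does not, and return $\ell_k$.

Theorem~\ref{thm:main} follows from the next three lemmas, which are proved in Appendix~\ref{app:whole}.

\begin{lemma}\label{lma:size}
At each scale, every vertex other than $s$ belongs to at most $\eps^{-f}\lambda^{O(f^2)}$ instances. The oracle has size $\eps^{-f}n\log(nW)\lambda^{O(f^2)}$, and is constructed in $\eps^{-f}(m+n)\log(nW)\lambda^{O(f^2)}$ time.
\end{lemma}

\begin{lemma}\label{lma:querytime}
A query takes $\eps^{-2f}\log\log(nW)\,\lambda^{O(f^2)}$ time.
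\end{lemma}

\begin{lemma}\label{lma:correct}
The answer to a query $(F,t)$ lies between $\Dist_{G-F}(s,t)$ and $(1+\eps)\cdot\Dist_{G-F}(s,t)$.
\end{lemma}

\section{Concluding Remarks}

For $(1+\eps)$-approximate single-source distances in directed graphs, any constant number of failures is as easy as one failure, up to factors polynomial in $\log(nW)$ and $1/\eps$. The following questions remain.
\begin{itemize}
\item The subgraph of Theorem~\ref{thm:subgraph} may need $\Omega(2^fn)$ edges even for reachability~\cite{BCR18}. Can the overhead $(\log n)^{O(f^2)}$ be reduced to $2^{O(f)}\mathrm{polylog}(n)$?
\item Must the exponent of $1/\eps$ grow with $f$?
\item Can the oracle be distributed into vertex labels of polylogarithmic length, as is possible for one failure~\cite{BCHR20}?
\end{itemize}

\appendix

\section{Correctness of the Core Oracle}\label{app:core}

We keep the query $(j,F,t)$ and the notation of Section~\ref{sec:core}.

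\subsection{Proof of Lemma~\ref{lma:order}}

\begin{proof}
An ancestor in $X$ of a vertex $v\in L_i$ either has level less than $i$ or lies on the heavy path of $v$. No vertex of level less than $i$ has failed. Hence $v$ is intact if and only if its heavy path has no failed vertex from the top down to $v$. In particular, all vertices of $J_0$ are intact, by the choice of $x$.

If $q=0$, then $u\preceq_0b$ means $\iota(u)\le\iota(b)$, so $u\in J_0$ is intact. Let $q\ge1$, so that $b$ and $x$ lie in the same $q$-block. If $u$ lies in an earlier block, then again $u\in J_0$. Otherwise, $u$ lies in the block of $b$ and $\iota(u)\ge\iota(b)$. Then all vertices with index in $[\iota(b),\iota(u)]$ belong to $J_q$, and none of them has failed. If $b$ and $u$ lie on the same heavy path, these vertices form a $b$-$u$ path of $T$. If not, the top of the heavy path of $u$ has its index in $(\iota(b),\iota(u)]$, so $u$ is intact.

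The consequences follow because a path of $T$ within $J_q$ avoids $F$ and has reduced length zero.
\end{proof}

\subsection{Proof of Lemma~\ref{lma:pieces}}

\begin{proof}
Call a vertex \emph{exposed} if it lies in a clean zone and is not intact. Such a vertex is not in $J_0$, and it has a failed vertex above it on its heavy path. Deleting $F$ splits the heavy paths of level $i$ into subpaths. Those that start immediately below a failed vertex of the same heavy path are called \emph{chains}. There are at most $r$ chains, they are disjoint intervals of $L_i$, and they contain all exposed vertices.

Among the shortest $s$-$t$ walks in $\bar H(j)-F$, let $R$ have the fewest edges outside $T$. By removing cycles we may assume that $R$ is a path. It has the following property.
\begin{quote}
$(*)$ If $u$ precedes $v$ on $R$, and $u$ is above $v$ on a chain, then $R[u,v]$ is the part of the chain from $u$ to $v$.
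\end{quote}
Indeed, that part of the chain avoids $F$, has length zero, and consists of edges of $T$. Any other $u$-$v$ path has an edge outside $T$, and could be replaced by it.

\emph{Cutting the path.}
Let $z$ be the last vertex of $R$ that is intact and lies in a clean zone. If there is none, let $z=s$. We have $z\ne t$, since $t$ is not intact. Every vertex of $R[z,t]$ other than $z$ is outside $L_i$, or in a dirty zone, or exposed.

Put $y_0=t$. As long as $y_{h-1}\ne z$, walk backward along $R$ from $y_{h-1}$, and stop at the first vertex $y_h$ such that either $y_h=z$, or $R[y_h,y_{h-1}]$ contains exposed vertices from $r+1$ different zones. Since $r+1\ge2$, we have $y_h\ne y_{h-1}$. Let $g$ be the index with $y_g=z$, and put $R_h=R[y_h,y_{h-1}]$. Property (P1) is immediate. For $1\le h<g$ the vertex $y_h$ is exposed, which gives (P2).

Let $C_h$ consist of all $q$ such that $J_q$ is dirty or contains an exposed vertex of $R_h$. Then $|C_h|\le(r-1)+(r+1)=2r$. Each $q\in C_h$ satisfies $q\ge1$ and $J_q\ne\emptyset$, so bit $q$ of $\iota(x)$ is zero. Thus $C_h$ is an admissible mask. Every vertex of $R_h$ other than $y_h$ is outside $L_i$ or in a zone $J_q$ with $q\in C_h$, and such zones are disjoint from $Z_{C_h}$. For $h\ge2$, the vertex $y_{h-1}$ is an exposed vertex of $R_h$, so its zone is one of them. This proves (P3).

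\emph{Counting the pieces.}
For a nonempty zone $J_q$ with $q\ge1$, let $e_q$ be the edge of $T$ from the vertex of largest index in $J_q$ to the next vertex of its heavy path, if there is one. Let $1\le h<g$. The path $R_h$ has exposed vertices in $r+1$ zones, and there are at most $r$ chains. So two of these vertices lie on the same chain and in different zones. Let $J_q$ be the zone of the upper one. Since zones and chains are intervals of $L_i$, the edge $e_q$ exists and lies on the chain between the two vertices. We charge $h$ to $q$.

Suppose that $h<h'$ are charged to the same $q$. On the unique chain containing $e_q$, the path $R_{h'}$ has a vertex $u$ above $e_q$, and $R_h$ has a vertex $v$ below $e_q$. As $R_{h'}$ comes before $R_h$ on $R$, the vertex $u$ precedes $v$. By $(*)$, the edge $e_q$ belongs to $R[y_{h'},y_{h-1}]$.

If four indices $h_1<h_2<h_3<h_4$ were charged to $q$, then $e_q$ would belong to both $R[y_{h_2},y_{h_1-1}]$ and $R[y_{h_4},y_{h_3-1}]$. These subpaths are edge-disjoint, a contradiction. Hence $g\le3\lambda+1\le4\lambda$.
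\end{proof}

\subsection{Proof of Lemma~\ref{lma:core}}

\begin{proof}
Let $\hat D$ be the minimum in the last line of Algorithm~\ref{alg:core}. By~\eqref{eq:reduced}, we have to show that $D(t)\le\hat D\le D(t)+8\lambda\eta$.

\emph{Lower bound.}
Suppose that $\Back(v,C,q,\alpha)$ returns $b$. Since $b$ passes, there is an $s$-$v$ path of length at most $\alpha$ in $A_{i,C,q}(\Rank_q(b))-F'$. This path also avoids $x$, because $x\in Z_C$. If its first edge is an initial edge of $\bar H$, then $D(v)\le\alpha$. Otherwise, its first edge is the copy of an edge leaving some $u\preceq_qb$. By Lemma~\ref{lma:order}, $u\notin F$ and $D(v)\le D(u)+\alpha\le D(b)+\alpha$. So $D(v)\le D(b)+\alpha$ in both cases.

By induction on $h$, every state $(v,a)\in S_h$ therefore satisfies $v\notin F$ and $D(t)\le D(v)+a\eta$. Moreover $\Finish(v)\ge D(v)$, because intact vertices have $D(v)=0$, and $A_{i,C}(j)-F'$ is a subgraph of $\bar H(j)-F$ for admissible $C$. Hence $\hat D\ge D(t)$.

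\emph{Upper bound.}
If $t$ is intact, the state $(t,0)$ gives $\hat D=0$. Otherwise, apply Lemma~\ref{lma:pieces}, and put $a_0=0$ and $a_h=a_{h-1}+\lceil\bar w(R_h)/\eta\rceil+1$. Then
\begin{equation}\label{eq:budget}
(a_h-a_{h-1})\eta\ge\bar w(R_h)+\eta
\qquad\text{and}\qquad
a_g\eta\le D(t)+2g\eta\le D(t)+8\lambda\eta.
\end{equation}
Since $D(t)\le\Delta$, all $a_h$ are at most $K$. It suffices to prove $\hat D\le a_g\eta$, so assume the contrary.

We show by induction on $h=0,\dots,g$ that $S_h$ contains a state $(v_h,a_h)$ of the following kind: $v_0=t$, and for $h\ge1$ the vertices $v_h$ and $y_h$ lie in a common clean zone $J_q$ and satisfy $v_h\preceq_qy_h$. The case $h=0$ is clear.

Let $h\ge1$. The vertex $v_{h-1}$ is not intact, since otherwise $\hat D\le a_{h-1}\eta\le a_g\eta$. If $h=1$, put $R'=R_1$. If $h\ge2$, Lemma~\ref{lma:order} gives a path of $T$ from $y_{h-1}$ to $v_{h-1}$ within their zone, and we let $R'$ be $R_h$ followed by this path. In both cases, $R'$ is a $y_h$-$v_{h-1}$ walk in $\bar H(j)-F$ with at least one edge and with length $\bar w(R_h)$. By (P3), all its vertices after the first lie outside $Z_{C_h}$. In particular, $v_{h-1}\notin Z_{C_h}$.

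If $y_h=s$, then $R'$ is a walk in $A_{i,C_h}(j)-F'$. So $\Finish(v_{h-1})\le\bar w(R_h)+\eta$, and~\eqref{eq:budget} gives $\hat D\le a_h\eta$, against our assumption.

Thus $y_h$ lies in a clean zone $J_q$, by (P2). Replace the first edge of $R'$ by its copy. This gives an $s$-$v_{h-1}$ walk of length $\bar w(R_h)$ in $A_{i,C_h,q}-F'$, which is present at every time from $\Rank_q(y_h)$ on. By~\eqref{eq:budget}, every $b\in J_q$ with $y_h\preceq_qb$ passes in the call $\Back(v_{h-1},C_h,q,(a_h-a_{h-1})\eta)$. By~\eqref{eq:search}, this call yields a candidate $b'\preceq_qy_h$ for $(h,q,a_h)$. The algorithm keeps the $\preceq_q$-first candidate, which we take as $v_h$. This completes the induction.

The case $h=g$ shows that $y_g\ne s$. So $y_g$ is intact by (P2), and $v_g$ is intact by Lemma~\ref{lma:order}. Then $\hat D\le a_g\eta$, a contradiction.

\emph{Running time.}
There are $4\lambda$ rounds, each with at most $(\lambda+1)(K+1)$ states. A state causes at most $(\lambda+1)^{2r+1}(K+1)$ calls of $\Back$ and one call of $\Finish$. The zones are intervals computed from $\iota(x)$, and intactness is decided by at most $r$ ancestor tests. Since $K=O(\lambda\Delta/\eta)$, the stated bounds follow.
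\end{proof}

\section{Correctness of the Timed Oracle}\label{app:timed}

We first compare the distances in the graphs of one interval.

\begin{lemma}\label{lma:step}
Let $I=[j_1,j_2]$ be a processed interval, and let $j\in I$, $F\subseteq\Vo(H_I)$, and $t\in\Vo(H_I)\setminus F$. Put $d=d_{H_I}(j,F,t)$. Each of the following values lies in $[d,d+\eta]$:
\begin{enumerate}
\item $d_{H_I^+}(j,F,t)$;
\item $p_I(t)$, if $F\cap X_I=\emptyset$ and $t\in X_I$;
\item $d_{H'_I}(j,F,t)$, if $F\cap X_I=\emptyset$ and $t\in U_I$. For $j=j_1$, this value equals $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The graphs $H_I(j)$ and $H_I^+(j)$ have the same edges, and a path contains at most one source edge. So the length of a path in $H_I^+(j)$ exceeds its length in $H_I(j)$ by $0$ or $\eta$, and by $0$ if $j=j_1$. This proves the first claim. It also shows that every $s$-$u$ path $Q$ in $H_I(j)$ satisfies
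\begin{equation}\label{eq:prefix}
p_I(u)\le w(Q)+\eta,\qquad\text{and}\qquad p_I(u)\le w(Q)\ \text{ if }j=j_1.
\end{equation}

Now let $F\cap X_I=\emptyset$. For $u\in X_I$, the $s$-$u$ path of $T_I$ stays in $X_I\cup\{s\}$, and its first edge is released in $H_I$ at or before $j_1$. It is therefore a path of length $p_I(u)$ in $H_I(j)-F$. Together with~\eqref{eq:prefix}, this proves the second claim.

For the third claim, take an $s$-$t$ path in $H'_I(j)-F$. If it starts with the newly added copy of an edge $(u,v)$, replace that copy by the tree path to $u$ followed by $(u,v)$. We obtain a path of the same length in $H_I(j)-F$, so $d_{H'_I}(j,F,t)\ge d$.

Conversely, take a shortest $s$-$t$ path in $H_I(j)-F$. If it avoids $X_I$, it is a path of $H'_I(j)-F$. Otherwise, let $u$ be its last vertex in $X_I$, and let $(u,v)$ be its next edge. Replace the prefix up to $v$ by the copy of $(u,v)$. By~\eqref{eq:prefix}, the length grows by at most $\eta$, and does not grow if $j=j_1$.
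\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:copies}]
Fix a vertex $v$, and abbreviate $d_{H'}(j,\emptyset,v)$ by $d_{H'}(j)$ for any timed graph $H'$ containing $v$. This is a nonincreasing function of $j$. For a processed interval $I=[j_1,j_2]$ with $v\in\Vo(H_I)$, call $[d_{H_I}(j_2),d_{H_I}(j_1)]\subseteq[0,\Delta]$ the \emph{range} of $I$.

Suppose that $v\in U_I$. The path to $v$ in $T_I$ starts with a penalized edge, so $p_I(v)\ge d_{H_I}(j_2)+\eta$. By~\eqref{eq:prefix}, $p_I(v)\le d_{H_I}(j_1)$. Hence the range of $I$ has length at least $\eta$. Furthermore, if the halves of $I$ are $[j_1,c]$ and $[c+1,j_2]$, the third claim of Lemma~\ref{lma:step} gives
\[
d_{H_I}(j_2)\le d_{H'_I}(j_2)\le d_{H'_I}(c+1)\le d_{H'_I}(c)\le d_{H'_I}(j_1)=d_{H_I}(j_1).
\]
So the ranges of the two halves have disjoint interiors and lie within the range of $I$.

By induction, the ranges at any one depth of the recursion have disjoint interiors. Thus at most $\Delta/\eta$ intervals of each depth satisfy $v\in U_I$, and this happens only at depths $0,\dots,\lambda-1$. Apart from $[0,2^\lambda-1]$, the intervals whose graphs contain $v$ are the halves of these intervals.
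\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:timed}]
The query maintains $j\in I$ and $F\cup\{t\}\subseteq\Vo(H_I)$. It moves to a half at most $\lambda$ times, because $U_I=\emptyset$ when $I$ is a single point. By the third claim of Lemma~\ref{lma:step}, each move increases $d_{H_I}(j,F,t)$ by an amount in $[0,\eta]$. By the first two claims, the answer at the last interval exceeds $d_{H_I}(j,F,t)$ by an amount in $[0,\eta+8\lambda\eta]$. The total error is therefore nonnegative and at most $(9\lambda+1)\eta\le10\lambda\eta$. At each interval, at most $r+1$ vertices are looked up in a sorted array.
\end{proof}

\section{Omitted Proofs in Section~\ref{sec:whole}}\label{app:whole}

We use that $\Delta/\eta_r\le\Delta/\eta_0=\eps^{-1}\lambda^{O(f)}$ for all $r$, and that an instance has at most $\sigma=\lambda(\lambda+2)(\lambda+1)^{2f}=\lambda^{O(f)}$ auxiliary graphs.

\begin{proof}[Proof of Lemma~\ref{lma:size}]
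Fix a scale and a vertex $v\ne s$. An instance can contain $v$ only if the instance that created it does. By Lemma~\ref{lma:copies}, an instance with parameter $r\ge1$ creates at most $M=\sigma(1+2\lambda\Delta/\eta_0)=\eps^{-1}\lambda^{O(f)}$ instances with parameter $r-1$ that contain $v$. So $v$ belongs to at most $1+M+\dots+M^f=\eps^{-f}\lambda^{O(f^2)}$ instances.

An instance $(H,T,r)$ has $\Vo(H)\ne\emptyset$ and occupies $O(\sigma|\Vo(H)|)$ words. Summing over all instances and the $O(\log(nW))$ scales gives the size bound.

Let $\deg(v)$ be the in-degree of $v$ in $G$. In-degrees at most double when an auxiliary graph is formed, and do not grow in Section~\ref{sec:timed}. Thus $v$ has in-degree at most $2^f(\deg(v)+1)$ in every constructed graph. We charge to an instance the work of forming its graph, running Dijkstra's algorithm, computing its stored data, and forming its auxiliary graphs and the graph $H'_I$, if any. For an instance $(H,T,r)$, this work is
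\[
O\Bigl(\sigma\lambda\,2^f\sum_{v\in\Vo(H)}(\deg(v)+1)\Bigr).
\]
Summing over all instances and scales gives the construction time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:querytime}]
Let $Q_r$ be the largest query time of a core oracle with parameter $r$, and put $Q_0=1$. Lemmas~\ref{lma:core} and~\ref{lma:timed} give $Q_r\le\eps^{-2}\lambda^{O(f)}\,(Q_{r-1}+f\lambda^2)$. Hence $Q_f\le\eps^{-2f}\lambda^{O(f^2)}$. The binary search inspects $O(\log\kappa)=O(\log\log(nW))$ scales.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lma:correct}]
We claim that $\textsf{Core}(H,T,r)$ builds an $(r,8\lambda\eta_r)$-core oracle. This is vacuous for $r=0$. If it holds for $r-1$, then by Lemma~\ref{lma:timed} and $10\lambda\eta_{r-1}=\eta_r$, the call $\textsf{Timed}(A,r-1)$ builds an $(r-1,\eta_r)$-timed oracle. Lemma~\ref{lma:core} then gives the claim for $r$.

Let $t\ne s$ and $d=\Dist_{G-F}(s,t)\ge1$. Since $8\lambda\eta_f\le\eps\Delta/4$, equation~\eqref{eq:cap} yields
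\[
\min\{d,2^k\}\le\ell_k\le\min\{d,2^k\}+\eps2^k/4 .
\]
Three facts follow. The index $0$ does not succeed. If $k$ succeeds, then $d<2^k$, and so $d\le\ell_k\le d+\eps2^k/4$. If $d\le2^k/2$, then $k$ succeeds.

A finite $d$ is at most $nW\le2^\kappa/2$. Hence $\kappa$ succeeds exactly when $d<\infty$. In that case the returned value is $\ell_k$, where $k$ succeeds and $k-1$ does not. The latter implies $d>2^k/4$, and therefore $d\le\ell_k\le(1+\eps)d$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:subgraph} and Corollary~\ref{cor:more}}

\begin{proof}[Proof of Theorem~\ref{thm:subgraph}]
Every edge of a constructed graph descends, by copying and by changes of weight and release time, from one edge of some $G_\Delta$ with the same head. Call that edge its \emph{origin}. Let $G'$ consist of the edges of $G$ that are origins of edges in the tree $T$ of some instance. An instance contributes at most one edge entering each of its vertices. So Lemma~\ref{lma:size} bounds the in-degrees of $G'$ and the time to compute it.

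Now consider running the construction on $G'$, with the same $n$, $W$, $f$, and $\eps$. We claim that ties can be broken so that every graph of this second run equals the corresponding graph of the first run without the edges whose origins lie in $E(G)\setminus E(G')$. This holds for the graphs $G_\Delta$. Suppose that it holds for the graph of an instance. All edges of the tree $T$ from the first run survive, so $T$ is still a shortest path tree, with the same distances and the same core. We choose it again, with the same heavy paths and lists. Once these are fixed, all constructions in Section~\ref{sec:outline} treat each edge separately. So the claim passes to the graphs derived next.

The two runs thus store the same data and give the same answer $\ell$ to a query $(F,t)$. Applying Lemma~\ref{lma:correct} to both runs gives $\Dist_{G'-F}(s,t)\le\ell\le(1+\eps)\cdot\Dist_{G-F}(s,t)$.
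\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:more}]
An undirected edge can be replaced by two opposite directed edges, which at most doubles the number of failures. So let $G$ be directed. Subdivide each edge by a new vertex, and give both halves the weight of the edge. This doubles all distances between original vertices and turns edge failures into vertex failures.

Apply Theorem~\ref{thm:subgraph} with accuracy $\eps/3$ to the subdivided graph. Let $G_1$ consist of the edges of $G$ whose second halves are retained. By the in-degree bound, $G_1$ has $\Ot(n)$ edges. It preserves the distances from $s$ within a factor of $1+\eps/3$ under any $f$ failures of vertices or edges. Now subdivide $G_1$ and apply Theorem~\ref{thm:main} with accuracy $\eps/3$. A query looks up the failed edges in a sorted list of $E(G_1)$, ignores those not found, and halves the answer of the oracle. Since $(1+\eps/3)^2\le1+\eps$, the first item follows. For reachability, use unit weights and $\eps=1$. The second item follows by building this oracle for every source.

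For the third item, we may assume that $G$ is strongly connected, as otherwise the answer is always negative. Fix any vertex $s$, and build reachability oracles from $s$ for $G$ and for its reverse. After the failures, the graph is strongly connected if and only if, for every failed edge $(u,v)$, the vertex $s$ still reaches $v$ and $u$ still reaches $s$. The condition is clearly necessary. It is sufficient because a path of $G$ from $s$ can be rerouted to the head of its last failed edge, and a path of $G$ to $s$ can be rerouted from the tail of its first failed edge. Testing it takes at most $2f$ queries.
\end{proof}

\end{document}
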